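\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fl{\mathfrak l}
\newcommand\fk{\mathfrak k}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fr{\mathfrak r}
\newcommand\fs{\mathfrak s}
\newcommand\ft{\mathfrak t}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fiso{\mathfrak{iso}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Heis}{Heis}
\newcommand\proof{\noindent{\sl Proof. }}
\newcommand\qed{\hspace*{\fill}$\Box$\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{co}[theo]{Corollary}
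\newtheorem{ex}[theo]{Example}
\newtheorem{re}[theo]{Remark}

\begin{document}
\title{Existence of compact pseudo-Riemannian manifolds with prescribed connected isometry group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine, up to a finite central subgroup, which connected Lie groups are the identity component of the isometry group of a compact pseudo-Riemannian manifold of unrestricted signature. A group occurs if and only if all simple factors of real rank at least two of its Levi subgroup have finite centre. Linear groups and solvable groups occur exactly. In particular, every finite-dimensional real Lie algebra is the algebra of all Killing fields of a compact pseudo-Riemannian manifold. The condition on the centre is necessary even for manifolds of finite volume.
\end{abstract}

\section{Introduction}

Our starting point is the theorem of Adams and Stuck \cite{AS} and Zeghib \cite{Ze} on the connected isometry group of a compact Lorentzian manifold. Locally, this group is the product of a compact group, an abelian group and at most one further factor, which is $\SL_2(\RR)$, a Heisenberg group or an oscillator group with rational frequencies. For compact Riemannian manifolds, the isometry groups are precisely the compact Lie groups \cite{BD,SZ}. The corresponding question in higher signature is recorded as open in Melnick's survey \cite{M}, see also the introduction of \cite{BGZ}.

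Most of what is known there concerns simple groups \cite{Z2,G,Q} or transitive actions. Baues and Globke \cite{BG} showed that a transitive solvable group of isometries of a compact manifold has a bi-invariant metric and a cocompact lattice. Kath \cite{K} decided which simply-connected indecomposable solvable groups with bi-invariant metric of index two have a lattice. Her answer is arithmetic and involves Salem numbers. Baues, Globke and Zeghib \cite{BGZ} described the Lie algebras of transitive groups in index at most two. In all these situations the groups are very special.

Here we treat the question without any assumption on the action or on the signature. We show that there is just one obstruction, up to finite central subgroups: a connected Lie group is the connected isometry group of a compact pseudo-Riemannian manifold if and only if its simple factors of real rank at least two have finite centre. Theorem~\ref{main} gives the precise statement. Thus there is no restriction at all on the Lie algebra. It need not be unimodular or algebraic, and its weights need not satisfy any arithmetic condition. There is, however, a restriction on the group. The universal cover of $\SU(n,1)$ occurs for every $n$, whereas that of $\SU(2,2)$ has no faithful isometric action on any manifold of finite volume.

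The existence proof has two parts. In the first one we remove superfluous Killing fields from a given manifold. Algebraic conditions are imposed by tensors on a compact quotient of $\SL_n(\RR)$, much as Gordeev and Popov \cite{GP} describe algebraic groups by bilinear maps. Non-algebraic conditions are imposed by a flat mapping torus, whose monodromy comes from a quadratic unit, like that of the simplest lattices in \cite{K}. In the second part we produce actions of non-linear groups. This uses lattices in Lie groups with bi-invariant metric and a theorem of Stover and Toledo \cite{ST} on complex hyperbolic lattices. The proof of necessity combines Zimmer's cocycle superrigidity \cite{Z1} with the study of local isometry orbits as in \cite{G}. Its decisive step is to conjugate a holonomy representation by field automorphisms of $\CC$. The conclusion is an analogue for isometric actions of Deligne's theorem on central extensions of arithmetic groups \cite{D}.

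\section{Isometry groups and their models}
\subsection{Basic facts}

All manifolds are connected. In Sections 2 and 3, manifolds, tensors and actions are real analytic. We write $\Iso(F)^0$ for the identity component of the isometry group of a pseudo-Riemannian manifold $F$ and $\fiso(F)$ for the space of its Killing fields. For a vector field $Y$ and a tensor $\tau$ we put $Y\cdot\tau=-L_Y\tau$. If $Y$ is induced by a group action, this is the derivative of the action on tensors.

Let $G$ be a connected Lie group. We call $G$ {\it realisable} if $G\cong\Iso(M)^0$ for a compact analytic pseudo-Riemannian manifold $M$, and {\it linear} if it has a faithful finite-dimensional representation. The {\it simple factors} of $G$ are the connected subgroups that belong to the simple ideals of a Levi subalgebra.

\begin{theo}\label{main}
For a connected Lie group $G$, the following are equivalent.
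\begin{enumerate}
\item[(i)] There is a finite central subgroup $\Phi\subset G$ such that $G/\Phi$ is realisable.
\item[(ii)] $G$ acts isometrically and with finite kernel on a smooth pseudo-Riemannian manifold of finite volume.
\item[(iii)] Every simple factor of $G$ of real rank at least two has finite centre.
\end{enumerate}
If $G$ is linear or solvable, then $G$ itself is realisable. A realisable group can be realised in every signature $(p,q)$ with $p$ and $q$ sufficiently large.
\end{theo}

Clearly, (i) implies (ii). We deduce (i) from (iii) in Section~\ref{S3} and (iii) from (ii) in Section~\ref{S4}. The following lemma allows us to work with several tensors instead of one metric.

\begin{lm}\label{base}
Let $F$ be a compact manifold with a metric $g_0$ and symmetric 2-tensors $g_1,\dots,g_k$, $k\ge0$. Let $\Sigma$ be a compact hyperbolic manifold of dimension at least two. Then $\Sigma\times F$ has a metric whose Killing fields are exactly the vector fields on $F$ that annihilate $g_0,\dots,g_k$. Every diffeomorphism of $F$ preserving these tensors preserves this metric.
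\end{lm}
\proof Choose functions $f_1,\dots,f_k$ on $\Sigma$ such that $1,f_1,\dots,f_k$ are linearly independent, and so small that $g_y=g_0+\sum f_i(y)g_i$ is non-degenerate for all $y\in\Sigma$. Put $g=\pm g_\Sigma+g_y$. Let $Y=Y'+Y''$ be a Killing field, where $Y'$ is tangent to $\Sigma$ and $Y''$ to $F$. Evaluated on two vectors tangent to $\Sigma$, the equation $L_Yg=0$ says that $Y'(\cdot,x)$ is a Killing field of $\Sigma$ for each $x\in F$. Hence $Y'=0$. The mixed part of the equation now says that $Y''$ does not depend on $y$. The remaining part reads $L_{Y''}g_0+\sum f_i(y)L_{Y''}g_i=0$, so $Y''$ annihilates each $g_i$. The other assertions are clear. \qed

For $k=0$, applied once with each sign, the lemma proves the assertion on signatures in Theorem~\ref{main}.

A {\it model} of $G$ is a pair $(F,W)$, where $F$ is a compact pseudo-Riemannian manifold with an isometric $G$-action and $W$ is a finite-dimensional $G$-invariant space of 1-forms on $F$. Its {\it residual algebra} is
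$$\fr(F,W)=\{Y\in\fiso(F)\mid Y\cdot W=0\}.$$
On a product of manifolds, a vector field that annihilates the pull-backs of metrics of all factors is a sum of Killing fields of the factors. So Lemma~\ref{base} turns finitely many models $(F_j,W_j)$ of $G$ into a model $(\Sigma\times\prod F_j,\bigoplus W_j)$ with residual algebra $\bigoplus\fr(F_j,W_j)$. We call it their {\it product}.

\subsection{Two examples of models}

Let $\Gamma$ be a torsion-free cocompact lattice in $\SL_n(\RR)$, $n\ge2$, see \cite{B1}. We endow $N_n=\SL_n(\RR)/\Gamma$ with the metric given by the trace form. The group $\SL_n(\RR)$ acts faithfully on $N_n$. The right-invariant 1-forms descend to $N_n$ and form the coadjoint module $\fsl_n^*$.

\begin{lm}\label{SLn}
We have $\fiso(N_n)=\fsl_n(\RR)$. In particular, $\fr(N_n,\fsl_n^*)=0$.
\end{lm}
\proof The functions $\xi(Y)$, where $\xi\in\fsl_n^*$ and $Y\in\fiso(N_n)$, span a finite-dimensional invariant subspace of $L^2(N_n)$. Finite-dimensional unitary representations of $\SL_n(\RR)$ are trivial. So these functions are constant, and $Y$ is right-invariant. \qed

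Now let $q$ be a non-degenerate quadratic form on $\RR^m$ and let $\alpha\in\GL_m(\ZZ)$ preserve $q$. The mapping torus
$$C_\alpha=(\RR\times\RR^m/\ZZ^m)\big/\big((t+1,x)\sim(t,\alpha x)\big)$$
has the flat metric $dt^2+q$. The flow of $\partial_t$ is isometric, and its time-one map is $\alpha$.

\begin{lm}\label{torus}
If $1$ is not an eigenvalue of $\alpha$, then $\fiso(C_\alpha)=\RR\,\partial_t$.
\end{lm}
\proof A Killing field lifts to a field $v\mapsto Av+w$ on $\RR^{1+m}$, where $A$ is skew. Invariance under $\ZZ^m$ gives $A\RR^m=0$. A skew map of rank at most one vanishes, so $A=0$. Invariance under the monodromy then gives $w\in\RR\,\partial_t$. \qed

We single out one mapping torus. Identify $\RR^4$ with the space of $2\times2$ matrices and put
$$q=\det,\qquad \alpha(x)=axu,\qquad a=\begin{pmatrix}2&1\\1&1\end{pmatrix},\quad u=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
The eigenvalues of $\alpha$ are $r^{\pm1}$, where $r=(3+\sqrt5)/2$. We call $C=C_\alpha$ the {\it clock}. The entries of $a^t\,dx\,u^t$ and the forms $\cos(2\pi t)\,dt$, $\sin(2\pi t)\,dt$ descend to $C$. They span a space $W_C$ on which the flow acts by a representation $\tau:\RR\to\GL(W_C)$. The functions $r^{\pm t}$, $t\,r^{\pm t}$ and $e^{\pm2\pi it}$ are complex linear combinations of its matrix coefficients. Consequently,
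\begin{equation}\label{poly}
t,\quad r^t,\quad e^{2\pi it}\quad\mbox{are polynomials in the entries of }\tau(t).
\end{equation}

\subsection{Linear groups and algebraic groups}

Clocks allow us to distinguish a linear group from its Zariski closure.

\begin{lm}\label{tie}
Let $E_0$ be a faithful representation of a connected Lie group $G$. There are a representation $E_1$ having $E_0$ as a direct summand and homomorphisms $\phi_1,\dots,\phi_k:G\to\RR$ with the following property. Let $G$ act on $E=E_1\oplus W_C^k$, using $\tau\circ\phi_j$ on the $j$-th copy of $W_C$, and let $H$ be its Zariski closure in $\GL(E)$. If $X\in\fh$ acts on each copy of $W_C$ by an element of $d\tau(\RR)$, then $X\in\fg$.
\end{lm}
\proof The group $G/\overline{[G,G]}$ is isomorphic to $\RR^a\times{\rm U}(1)^b$. Its coordinates are homomorphisms $x_1,\dots,x_a:G\to\RR$ and $\theta_1,\dots,\theta_b:G\to{\rm U}(1)$. Put $E_1=E_0\oplus\CC^b$, where $G$ acts on the real vector space $\CC^b$ by the $\theta_l$. Let $\mathbf G$ be the complex Zariski closure of $G$ in $\GL(E_1\otimes_\RR\CC)$. The Lie algebra of $[\mathbf G,\mathbf G]$ is $[\fg,\fg]\otimes\CC$, see \cite[\S7]{B2}. The quotient $\mathbf G/[\mathbf G,\mathbf G]$ is a product of copies of $\CC^*$ and $\CC$, with coordinates $\chi_j$ and $\eta_j$, respectively. On $G$, each $\eta_j$ is a complex linear combination of the $x_l$, and
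$$\chi_j=r^{\lambda_j}\,e^{2\pi i\mu_j}\,\theta_1^{n_{j1}}\cdots\theta_b^{n_{jb}},$$
where $n_{jl}\in\ZZ$ and $\lambda_j,\mu_j$ are real linear combinations of the $x_l$. Let $\phi_1,\dots,\phi_k$ be the list of all $x_l$, $\lambda_j$ and $\mu_j$. By (\ref{poly}), all relations just stated are identities between regular functions on $H$. They hold on $G$, hence on $H$.

Take $X$ as in the statement. After subtracting an element of $\fg$, we may assume that $X$ vanishes on $\CC^b$ and on the copies of $W_C$ that belong to $x_1,\dots,x_a$. We evaluate our identities on $\exp(tX)$. Those for $\lambda_j$ and $\mu_j$ show that $X$ vanishes on all copies of $W_C$. The others then show $d\chi_j(X)=d\eta_j(X)=0$. Hence $X$ agrees on $E_1$ with an element of $[\fg,\fg]$. This element also vanishes on $W_C^k$, so it equals $X$. \qed

Algebraic groups, in turn, can be described by symmetric bilinear forms.

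\begin{lm}\label{forms}
Let $H\subset\GL(E)$ be a real algebraic group. There is an embedding $H\subset\SL_n(\RR)$, $n\ge2$, such that $\fsl_n^*$ contains $E^*$ as an $H$-submodule and such that every $X\in\fsl_n(\RR)$ annihilating all $H$-invariant symmetric bilinear forms on $\fsl_n(\RR)$ lies in $\fh$.
\end{lm}
\proof By Chevalley's theorem, $H$ is the stabiliser in $\GL(E)$ of a subspace $U\subset T^m$, where $T=\bigoplus_{k=0}^dE^{\otimes k}$ and $d,m\ge1$ are suitably chosen. Put $V=T\oplus U\oplus T^*\oplus U^*$ and $\RR^n=V\oplus\RR$. Then $H\subset\SL_n(\RR)$, and
$$\fsl_n^*\cong\fsl_n(\RR)=\mathfrak{gl}(V)\oplus V\oplus V^*$$
contains $E^*$. Let $X$ annihilate all invariant symmetric forms. If $\xi\in\fsl_n(\RR)$ commutes with $H$, then $\tr(\xi\,\cdot\,)^2$ is such a form, so $[X,\xi]=0$. Thus $X={\rm diag}(D+c,c)$, where $c\in\RR$ and $D\in\mathfrak{gl}(V)$ commutes with all $H$-endomorphisms of $V$. On the three summands above, $X$ acts by the natural action of $D$.

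An $H$-invariant bilinear map $V\times V\to V$ is the same as an invariant pairing of $\mathfrak{gl}(V)$ with $V$. So it defines an invariant symmetric form, and $D$ is a derivation of it. We apply this to the products $E^{\otimes k}\times E^{\otimes l}\to E^{\otimes(k+l)}$ and to the pairings of $T$ with $T^*$ and of $U$ with $U^*$, with values in $E^{\otimes0}$. It follows that $D|_T$ is induced by $X_0=D|_E$, and that $D$ acts on $T^*$ and $U^*$ by the dual actions. Since $D$ commutes with the $m$ coordinate maps $U\to T$, the element $X_0$ preserves $U$ and induces $D|_U$. Hence $X_0\in\fh$ and $\tr D=0$. Finally, $\tr X=0$ gives $c=0$. \qed

\section{Existence of manifolds with prescribed group}\label{S3}
\subsection{Linear groups}

\begin{pr}\label{cut}
Let $(F,W)$ be a model of a connected Lie group $G$, and let $K$ be the kernel of the action on $F$. If every element of $\fr(F,W)$ is induced by an element of $\fg$, then $G/K$ is realisable.
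\end{pr}
\proof Let $\bar G$ be the quotient of $G$ by the kernel of its action on $W$. We apply Lemma~\ref{tie} to $\bar G$ and $E_0=W$, and then Lemma~\ref{forms} to the resulting group $H\subset\GL(E)$. The group $G$ acts on $F\times N_n\times C^k$, namely through $\bar G\subset H\subset\SL_n(\RR)$ on $N_n$ and through the $\phi_j$ on the clocks. The kernel of this action is $K$. We consider the following $G$-invariant symmetric tensors.
\begin{enumerate}
\item[(a)] The metrics of the factors.
\item[(b)] The right-invariant tensors on $N_n$ given by a basis of the $H$-invariant symmetric forms on $\fsl_n(\RR)$.
\item[(c)] For each of the summands $W,W_C,\dots,W_C$ of $E$, the tensor $\sum_i\omega_i\odot\xi^i$. Here $(\omega_i)$ is a basis of the summand, viewed as 1-forms on the corresponding factor. The dual basis $(\xi^i)$ lies in $E^*\subset\fsl_n^*$ and is viewed as 1-forms on $N_n$.
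\end{enumerate}
By Lemma~\ref{base}, it suffices to show that a vector field annihilating all these tensors is induced by $\fg$.

By (a) and Lemmas~\ref{SLn} and \ref{torus}, such a field has the form $(Y,X,s_1\partial_t,\dots,s_k\partial_t)$ with $Y\in\fiso(F)$, $X\in\fsl_n(\RR)$ and $s_j\in\RR$. By (b), we have $X\in\fh$. Let $X\omega$ denote the action of $X$ on $E$. For the summand $W$, condition (c) now reads
$$\textstyle\sum_i(Y\cdot\omega_i-X\omega_i)\odot\xi^i=0.$$
The $\xi^i$ are pointwise linearly independent, so $Y\cdot\omega=X\omega$ for all $\omega\in W$. In the same way, $X$ acts on the $j$-th copy of $W_C$ by $d\tau(s_j)$. Lemma~\ref{tie} shows that $X\in\bar\fg$, and then $s_j=d\phi_j(X)$. After subtracting the field induced by a preimage of $X$ in $\fg$, we are left with $(Y',0,\dots,0)$, where $Y'\in\fr(F,W)$. By assumption, $Y'$ is induced by some $X'\in\fg$. Since $X'$ annihilates $W$, it maps to zero in $\bar\fg$. So $X'$ induces $(Y',0,\dots,0)$. \qed

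\begin{co}\label{lin}
Every connected linear Lie group is realisable. Every finite-dimensional real Lie algebra is the algebra of all Killing fields of a compact pseudo-Riemannian manifold.
\end{co}
\proof A linear group embeds into some $\SL_n(\RR)$, so Proposition~\ref{cut} applies to the model $(N_n,\fsl_n^*)$. The second assertion follows from Ado's theorem. \qed

\subsection{Some non-linear groups}

For $m\ge2$, let $P_m$ be the group of real matrices
$$\begin{pmatrix}1&a&c\\0&g&b\\0&0&1\end{pmatrix},\qquad g\in\SL_m(\RR),\quad a\in(\RR^m)^*,\quad b\in\RR^m,\quad c\in\RR.$$
We identify its centre with $\RR$ by means of $c$. The matrices with $g=1$ form the Heisenberg group $\Heis_m$, which is defined for all $m\ge0$. For $A=\RR$ and $A=\RR/\ZZ$ we put $P_m^A=P_m$ and $P_m^A=P_m/\ZZ$, respectively. We write central subgroups such as $A$ additively.

\begin{lm}\label{Pm}
The groups $P_m^A$ are realisable.
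\end{lm}
\proof By Corollary~\ref{lin}, we only have to consider $A=\RR/\ZZ$. Let $\mathcal D$ be a central division algebra over $\QQ$ with $\mathcal D\otimes\RR\cong M_m(\RR)$. The quadruples $(g,a,b,c)\in\SL_1(\mathcal D)\times\mathcal D\times\mathcal D\times\QQ$ with multiplication
$$(g,a,b,c)(g',a',b',c')=(gg',\ a'+ag',\ b+gb',\ c+c'+\tr(ab'))$$
are the rational points of an algebraic group. Its group $L$ of real points contains $P_m$, if we take $a$ in the first row and $b$ in the first column. The Lie algebra $\fl$ is perfect, and its centre is that of $\fp_m$. The group $L\ltimes\fl^*$ has a bi-invariant metric, given by the pairing of $\fl$ with $\fl^*$. Because $\fl$ is perfect, the centre of $\fl\ltimes\fl^*$ is again that of $\fp_m$.

The group $L\ltimes\fl^*$ is defined over $\QQ$, its radical is unipotent, and its Levi subgroup $\SL_1(\mathcal D)$ is anisotropic over $\QQ$. An arithmetic subgroup $\Gamma$ is therefore a cocompact lattice \cite{BHC}. It is Zariski dense, and it meets the centre $\RR$ in a lattice. Put $F=(L\ltimes\fl^*)/\Gamma$ and let $W$ be the space of right-invariant 1-forms. A vector field annihilating $W$ lifts to a left-invariant field that is fixed by $\Ad(\Gamma)$, hence central. So $\fr(F,W)$ is induced by $\fp_m$. The kernel of the action of $P_m$ on $F$ is discrete, hence central, so it equals $\Gamma\cap\RR$. Since $P_m/(\Gamma\cap\RR)\cong P_m/\ZZ$, Proposition~\ref{cut} applies. \qed

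For the rest of this section, $S$ denotes a finite, possibly empty, product of universal covers of groups $\SU(n,1)$, $n\ge1$. Its centre $Z(S)$ is free abelian. We need the following result of Stover and Toledo, see \cite[Thm.~1.1 and the outline of its proof in \S1]{ST}. For $n=1$ it is a classical property of surface groups.
\begin{quote}
The group ${\rm PU}(n,1)$ has a torsion-free cocompact lattice $\Delta$ such that the class of the central extension given by its preimage in the universal cover lies in the image of the cup product $\bigwedge^2H^1(\Delta,\QQ)\to H^2(\Delta,\QQ)$.
\end{quote}
Let $\Gamma\subset S$ be the product of the preimages of such lattices. Given a homomorphism $\kappa:Z(S)\to\RR$, we push the class of the extension $\Gamma\to\Gamma/Z(S)$ forward by $\kappa$. The result can be written as $\sum_{j=1}^ka_j\cup b_j$ with $2k$ linearly independent homomorphisms $a_j,b_j:\Gamma/Z(S)\to\RR$. Up to the sign of the $a_j$, this says that there is a function $c:\Gamma\to\RR$ extending $\kappa$ with $c(\gamma\gamma')=c(\gamma)+c(\gamma')+\sum a_j(\gamma)b_j(\gamma')$. Thus $\kappa$ extends to a homomorphism
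\begin{equation}\label{rho}
\rho=(a,b,c):\Gamma\longrightarrow\Heis_k
\end{equation}
whose image is Zariski dense modulo the centre. If $\kappa$ is rational, we can choose $\rho$ rational.

\begin{lm}\label{twist}
\begin{enumerate}
\item Let $A$ be $\RR$ or $\RR/\ZZ$, and let $\kappa:Z(S)\to A$ be a homomorphism. The group $(S\times P_m^A)/\{(z,-\kappa(z))\mid z\in Z(S)\}$ has a model on which $A$ acts faithfully and whose residual algebra is induced by the Lie algebra of $A$.
\item Let $\kappa:Z(S)\to\ZZ$ be a homomorphism. For some integer $e'\ge1$, the group $(S\times\RR)/\{(z,-e'\kappa(z))\mid z\in Z(S)\}$ has a model on which $\RR$ acts faithfully and whose residual algebra is zero.
\end{enumerate}
\end{lm}
\proof Let $(F',W')$ be a model of a connected group $Q$. Suppose that $\rho:\Gamma\to\Iso(F')$ is a homomorphism whose image commutes with $Q$ and fixes each element of $W'$. The group $S\times Q$ acts on the compact manifold
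$$F=(S\times F')\big/\big((s\gamma,y)\sim(s,\rho(\gamma)y)\big),$$
and $z\in Z(S)$ acts as $\rho(z)$ does on the fibres $F'$. Let $W$ be spanned by $W'$ and the right-invariant 1-forms of $S$. We apply Lemma~\ref{base} to the two tensors on $F$ given by the Killing form of $S$ and by the metric of $F'$. This yields a model of $S\times Q$. An element of its residual algebra lifts to a $\Gamma$-invariant sum $Y_1+Y_2$ of fields on $S$ and on $F'$. The field $Y_1$ is left-invariant and fixed by $\Ad(\Gamma)$, so it vanishes by Borel's density theorem. Thus the residual algebra consists of the $\rho(\Gamma)$-invariant elements of $\fr(F',W')$.

For the first assertion, lift $\kappa$ to $\RR$ and take $\rho$ from (\ref{rho}). By Lemma~\ref{Pm}, there is $F'$ with $\Iso(F')^0=P_{m+k}^A$. Splitting the coordinates of $\RR^{m+k}$, we obtain commuting copies of $Q=P_m^A$ and of the image of $\Heis_k$ in this group. Let $W'$ consist of the 1-forms dual to the Killing fields in $\fp_m$. A $\rho(\Gamma)$-invariant element of $\fr(F',W')$ commutes with $\fp_m$ and with $\Heis_k$. So it commutes with $\Heis_{m+k}$, and is therefore central.

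For the second assertion, take $\rho$ rational. Since $\Gamma$ is finitely generated, conjugation by a diagonal matrix turns $\rho$ into a homomorphism to $\Heis_k(\ZZ)$ that extends $e'\kappa$ for an even integer $e'>0$. The group $\Heis_k(\ZZ)$ acts on the sum of $\ZZ^{k+2}$ and its dual and preserves their pairing. Let $\zeta$ be the action of the central element $c=1$. Put $\alpha=-\zeta$ and $F'=C_\alpha$, and let $Q=\RR$ be the flow of $\partial_t$. It is faithful because $\alpha$ has infinite order. The group $\Heis_k(\ZZ)$ acts isometrically on $F'$ and commutes with the flow. Moreover, $\rho(z)=\alpha^{e'\kappa(z)}$ is the flow at time $e'\kappa(z)$. Let $W'$ be spanned by $\cos(2\pi t)\,dt$ and $\sin(2\pi t)\,dt$. Then $\fr(F',W')=0$ by Lemma~\ref{torus}. \qed

\subsection{The general case}

Recall from \cite[Ch.~XVIII]{Ho} that a connected Lie group is linear if and only if it is a semidirect product $H\ltimes B$, where $B$ is simply-connected and solvable and $H$ is a connected linear reductive group with compact centre. All finite-dimensional representations of such an $H$ are semisimple.

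\begin{lm}\label{central}
Let $G$ satisfy condition (iii) of Theorem~\ref{main}. Let $A$ be a closed central subgroup isomorphic to $\RR$, $\RR/\ZZ$ or $\ZZ$ such that $G/A$ is linear. Then $G$ has a model on which $A$ acts with finite kernel and whose residual algebra is induced by the Lie algebra of $A$. If $G$ is solvable, the kernel can be made trivial.
\end{lm}
\proof We map $G$ to one of the groups of Lemma~\ref{twist}. Write $G/A=H\ltimes B$ as above. The universal cover of $H$ is $\tilde H=S\times S'\times\RR^b$, where $S$ collects the simple factors of type $\mathfrak{su}(n,1)$ and $S'$ the other ones. We denote the components of $h\in\tilde H$ by $h_1,h_2,h_3$. Put $D=\pi_1(H)\subset\tilde H$. Since $H$ acts semisimply on $\fg$, the Lie algebra of $A$ has an invariant complement in the preimage of $\fh$. This complement is a subalgebra. So the map $\tilde H\to G/A$ lifts to a homomorphism $s:\tilde H\to G$, which restricts to $\kappa:D\to A$.

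Put $A^+=\RR$ if $A=\ZZ$, and $A^+=A$ otherwise. We claim that there are an integer $e\ge1$ and homomorphisms $\kappa':Z(S)\to A$ and $\ell:\RR^b\to A^+$ with
\begin{equation}\label{split}
e\,\kappa(d)=\kappa'(d_1)+e\,\ell(d_3),\qquad d\in D.
\end{equation}
Put $D'=D\cap(S'\times\RR^b)$. Both $H/[H,H]$ and the connected centre of $H$ are tori of dimension $b$, so $D$ and $D'$ both project onto lattices in $\RR^b$. Hence $D'=(D\cap S')\times D''$, where $D''$ projects isomorphically onto a lattice. Choose $\ell$ such that $\ell(d_3)=\kappa(d)$ for $d\in D''$. The group $s(S')$ has finite centre. For its factors of real rank at least two this is our assumption, and for the others it is automatic. So $\kappa(D\cap S')$ is finite, of order $e$, say. Then $e(\kappa-\ell)$ factors through $D/D'\subset Z(S)$. It extends to $Z(S)$ because $A^+$ is divisible. If $A=\ZZ$, then $\kappa-\ell$ is rational, so we can choose a rational extension, and it becomes integral after $e$ is replaced by a multiple. This proves (\ref{split}). If $G$ is solvable and $A$ is connected, then $e=1$.

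Suppose first that $A=\ZZ$. Then $G=(\tilde H/\ker\kappa)\ltimes B$. Apply the second part of Lemma~\ref{twist} to $\kappa'$, and map $\tilde H$ to the group considered there by $h\mapsto[h_1,e'e\,\ell(h_3)]$. By (\ref{split}), an element $d\in D$ goes to $[1,e'e\,\kappa(d)]$. So we obtain a homomorphism on $G$ that is injective on $A$, as required.

Now let $A$ be connected. Let $\hat B$ be the universal cover of the preimage of $B$ in $G$. It is a central extension of $B$ by the universal cover $\RR$ of $A$. The group $H$ acts on $\hat B$, and $\hat G=H\ltimes\hat B$ is linear. Moreover, $G$ is the quotient of $\tilde H\ltimes\hat B$ by the group of pairs $(d,c)\in D\times\RR$ with $\kappa(d)+c=0$ in $A$.

We construct a homomorphism $\psi:\hat G\to P_m$ that restricts to $c\mapsto ec$ on the central subgroup $\RR$. Let $Y$ span the Lie algebra of this subgroup. There is a representation $V$ of $\hat G$ in which $Y$ is nilpotent and non-zero. Indeed, if $Y\in[\hat\fg,\hat\fg]$, then $Y$ has trace zero on each of its generalised eigenspaces, so any faithful representation will do. Otherwise there is a homomorphism $\hat G\to\RR$ that is trivial on $H$ but not on $Y$, and we use unipotent $2\times2$ matrices. Let $V_0$ be an irreducible quotient of the submodule $YV$. Then $Y$ vanishes on $V_0$. After replacing $V$ by $V\otimes V_0^*$, we may therefore assume that $YV$ carries a non-zero invariant linear form. We divide $V$ by the kernel of this form. Then $Y$ acts as $x\mapsto\lambda(x)v$ with an invariant vector $v\ne0$ and an invariant linear form $\lambda\ne0$, and $\lambda(v)=0$. We add $(\det V)^{-1}$ and a trivial summand to $V$. A suitably scaled basis adapted to the flag $\RR v\subset\ker\lambda$ now gives $\psi$.

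Apply the first part of Lemma~\ref{twist} to $\kappa'$, and map $\tilde H\ltimes\hat B$ to the group considered there by
$$(h,y)\longmapsto\big[h_1,\ \psi(hD,y)\cdot e\,\ell(h_3)\big].$$
By (\ref{split}), a pair $(d,c)\in D\times\RR$ goes to $[1,e(\kappa(d)+c)]$. So the map descends to $G$, and on $A$ it is multiplication by $e$. \qed

\noindent{\sl Proof of the existence statements in Theorem~\ref{main}.}
Let $G$ satisfy (iii). The centre of a connected Lie group is compactly generated, so
$$Z(G)=A_1\times\dots\times A_k\times\Phi_0,$$
where $\Phi_0$ is finite and each $A_j$ is isomorphic to $\RR$, $\RR/\ZZ$ or $\ZZ$. Let $G_j$ be the quotient of $G$ by all these factors except $A_j$. Then $G_j/A_j=\Ad(G)$ is linear, and Lemma~\ref{central} provides a model $F_j$ of $G_j$. Lemma~\ref{SLn} provides a model $F_0$ of $\Ad(G)$ with faithful action and residual algebra zero. We regard $F_0,\dots,F_k$ as models of $G$ and form their product. The group $A_j$ acts trivially on $F_i$ for $i\ne j$. Therefore the residual algebra of the product is induced by the centre of $\fg$, and the kernel $\Phi$ of the action is finite and central. By Proposition~\ref{cut}, $G/\Phi$ is realisable.

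Linear groups were treated in Corollary~\ref{lin}. If $G$ is solvable, then $\Ad(G)=T\ltimes B$ with a torus $T$ and a simply-connected solvable group $B$. Each connected cover of this group has the same form, so $G/Z(G)^0$ is linear. We can thus run the argument with $Z(G)^0$ in place of $Z(G)$. Then $\Phi_0$ is trivial and each $A_j$ acts faithfully, so $\Phi$ is trivial. \qed

\begin{ex}{\rm
The generalised oscillator groups ${\rm Osc}_{1,q}(1,\mu)$ are realisable for all values of $\mu$, although only countably many of them have a lattice \cite{K}. The two-dimensional non-abelian group is realisable, which fails in Lorentzian signature \cite{AS,Ze}. If $G$ satisfies (iii) and has torsion-free centre, then $\Phi$ is trivial. Hence the universal covers of $\SL_2(\RR)$ and of $\SU(n,1)$ are realisable.}
\end{ex}

\section{Groups with a simple factor of higher rank}\label{S4}

In this section $S$ is a simply-connected simple Lie group of real rank at least two. Let $\bar S$ be the group of real points of the simply-connected algebraic group with Lie algebra $\fs$, and let $Z$ be the kernel of the covering $S\to\bar S$. The group $Z$ is finitely generated and has finite index in the centre of $S$. Every finite-dimensional representation of $S$ is trivial on $Z$. The following theorem shows that (ii) implies (iii), and so completes the proof of Theorem~\ref{main}.

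\begin{theo}\label{obstr}
If $S$ acts isometrically on a smooth pseudo-Riemannian manifold $M$ of finite volume, then the image of $Z$ in $\Iso(M)$ is finite.
\end{theo}

\subsection{Cocycles}

By an {\it $S$-space} we mean a standard probability space with an ergodic measure-preserving action of $S$. An {\it extension} of an $S$-space $X$ is an $S$-space with an equivariant measure-preserving map to $X$. We call an open subgroup of a real algebraic group {\it almost algebraic}. We use the following known facts.
\begin{enumerate}
\item[(F1)] Let a connected semisimple group without compact factors act linearly on $V$. Each invariant probability measure on the projective space of $V$ is carried by lines of fixed vectors \cite{F}. Applied to $V\oplus\RR$, this shows that invariant probability measures on $V$ are carried by fixed vectors.
\item[(F2)] The group $S$ has property (T) \cite[Thm.~3.5.2]{BHV}. So a cocycle over an $S$-space with values in an amenable Lie group is cohomologous to one with values in a compact subgroup $K$ \cite[Thm.~9.1.1]{Z1}. It becomes a coboundary over an extension, namely an ergodic component of the skew product with $K$.
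\item[(F3)] Suppose that a cocycle with values in an almost algebraic group admits an equivariant measurable map to a Grassmannian. Then this map takes values in one orbit, and the cocycle is cohomologous to one with values in a stabiliser \cite[Lemma~5.2.11]{Z1}.
\item[(F4)] Consider a cocycle over an $\bar S$-space with values in a connected non-compact simple group with trivial centre. If it is not cohomologous to one with values in a proper almost algebraic subgroup, then it is cohomologous to a homomorphism \cite[Thm.~5.2.5]{Z1}.
\end{enumerate}
The usual versions of (F4) for arbitrary algebraic targets \cite{Z3,FM} are formulated for groups with finite centre and integrable cocycles. Neither assumption is available here, so we derive the statement that we need.

\begin{pr}\label{coc}
Let $\alpha$ be a Borel cocycle over an $S$-space $X$ with values in a real algebraic group. Over some extension of $X$, it is cohomologous to a homomorphism from $S$.
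\end{pr}

We first prove a lemma. For a representation $(\pi,V)$ of $S$, let $L^0(X,V)$ be the space of measurable maps, with convergence in measure and the action $(sf)(x)=\pi(s)f(s^{-1}x)$. Boundedness will always mean boundedness in measure.

\begin{lm}\label{H1}
If $V$ is finite-dimensional and $V^S=0$, then every continuous map $b:S\to L^0(X,V)$ with $b(st)=b(s)+s\,b(t)$ has the form $b(s)=f-sf$.
\end{lm}
\proof We look for a fixed point of the affine action $f\mapsto sf+b(s)$. Let $A=\exp\mathfrak a$ for a maximal split subalgebra $\mathfrak a\subset\fs$. By Mautner's lemma, each $a\ne1$ in $A$ is ergodic on $X$. So the vectors fixed by the linear action of $a$ are constant maps. For a root $\beta$, let $S_\beta$ be the simple subgroup generated by the root spaces $\fs_{\pm\beta}$. Write $V=V'_\beta\oplus V''_\beta$, where $V_\beta''$ is the space of $S_\beta$-fixed vectors and $V_\beta'$ is its $S_\beta$-invariant complement. Both summands are $A$-invariant. Let $b'$ and $b''$ be the components of $b$.

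We first observe that a sequence $f_n$ in $L^0(X,V'_\beta)$ is bounded if $sf_n-f_n$ is bounded for each $s\in S_\beta$. Indeed, add the sphere of directions to $V'_\beta$ and take a limit of the distributions of the $f_n$. Its part on the sphere is $S_\beta$-invariant, so it vanishes by (F1).

As the rank is at least two, there is $a\ne1$ in $\exp(\ker\beta)$. It commutes with $S_\beta$. We claim that $a$ has a fixed point in $L^0(X,V'_\beta)$ for the affine action. We may treat each eigenspace of $\pi(a)$ in $V_\beta'$ separately. Replacing $a$ by $a^{-1}$ if necessary, we may assume that the eigenvalue $\lambda$ satisfies $0<\lambda\le1$. For $s\in S_\beta$, the sequence
$$(s-1)\,b'(a^n)=(a^n-1)\,b'(s),\qquad n\ge0,$$
is bounded. Hence $b'(a^n)$ is bounded. If $\lambda<1$, then $b'(a^{n+m})-b'(a^n)=a^nb'(a^m)$ shows that $b'(a^n)$ converges, and the limit is a fixed point. If $\lambda=1$, we use that a real function with bounded Birkhoff sums is a coboundary \cite[Thm.~11.8]{Sch}. This proves the claim.

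The fixed points of $a$ form a finite-dimensional affine space, whose translations are constant maps. The semisimple group $S_\beta$ acts on it and has a fixed point $f_\beta$. This point is unique because $V'_\beta$ has no non-zero $S_\beta$-fixed vector. So it is also fixed by $A$. Since $V^S=0$, the map $V\to\bigoplus_\beta V'_\beta$ is injective. Applying an $A$-equivariant left inverse to $(f_\beta)_\beta$, we obtain a fixed point of $A$ in $L^0(X,V)$. We take it as the origin, so that $b|_A=0$.

Now each $f_\beta$ is fixed by the linear action of $A$, hence constant. So $b'(s)$ is constant for $s\in S_\beta$. For $u\in\exp\fs_{\pm\beta}$, choose $a_1\in A\cap S_\beta$ with $a_1^nua_1^{-n}\to1$. Then $b''(a_1^nua_1^{-n})=a_1^nb''(u)$ tends to zero and has the same distribution as $b''(u)$. Thus $b''(u)=0$. The root groups generate $S$, so $b$ takes values in the constant maps. Whitehead's lemma finishes the proof. \qed

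\noindent{\sl Proof of Proposition~\ref{coc}.}
By passing to an extension and to a cohomologous cocycle, we arrange that $\alpha$ takes values in an almost algebraic group $H$ of the smallest possible dimension. By (F2) we may take $H$ connected. The induced cocycles in almost algebraic quotients of $H$ are minimal in the same sense, and minimality persists under further extensions. By (F2), $H$ has no amenable almost algebraic quotient of positive dimension. So $H=L\ltimes U$, where $U$ is unipotent and $L$ is semisimple without compact factors.

Let $Q$ be a simple factor of the adjoint group of $L$, and denote the induced cocycle in $Q\subset\SL(\fq)$ again by $\alpha$. We show that it is cohomologous to one that is trivial on $Z$. Let $\mathcal P$ be the compact space of non-zero positive semidefinite forms on $\fq$ modulo scaling. Fix a definite form $h$, and put $h_z(x)=\alpha(z,x)^*h$ for $z\in Z$. We average the distributions of $(x,[h_z(x)])$ over F\o lner sets of $Z$ and pass to a limit. This gives a $Z$-invariant probability measure $\nu$ on the skew product $X\times\mathcal P$ that projects to the measure of $X$. For $s\in S$, the measure $s^{-1}\nu$ arises in the same way from the forms
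$$h'_z(x)=\alpha(s,x)^*h_z(sx)=\alpha(z,x)^*\alpha(s,zx)^*h.$$
We have $C^{-1}h_z\le h'_z\le Ch_z$ outside a set whose measure tends to zero as $C\to\infty$, uniformly in $z$. A limit of the averaged joint distributions is therefore a coupling of $\nu$ and $s^{-1}\nu$ in which the two forms have the same kernel. Hence the image of $\nu$ under $(x,[h'])\mapsto(x,\ker h')$ is $S$-invariant. If non-zero kernels had positive mass, an ergodic component would be an extension of $X$ with an equivariant field of proper non-zero subspaces of $\fq$. Since $\fq$ is simple, this contradicts (F3) and minimality.

So the fibre measures $\nu_x$ live on the symmetric space of definite forms of determinant one. Consider the set of points whose closed $R$-ball has $\nu_x$-mass at least $2/3$, where $R$ is the least positive integer for which this set is non-empty. It is bounded, and its circumcentre is a definite form that depends $Z$-equivariantly on $x$.

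The values of all $Z$-equivariant maps $X\to S^2\fq^*$ span an $S$-equivariant field of subspaces. By (F3) and minimality, this field is a constant $Q$-submodule $E$. It contains a definite form, so $Q$ acts faithfully on $E$. Patching $Z$-equivariant maps along $Z$-invariant subsets of $X$, we obtain a $Z$-equivariant map from $X$ to the space of bases of $E$. The group $Q$ acts freely and properly on this space, so we also obtain a $Z$-equivariant map $X\to Q$. Thus we may assume $\alpha(z,x)=1$ for $z\in Z$. Then $\alpha(s,zx)=\alpha(s,x)$, and $\alpha$ descends to a cocycle of $\bar S$ on the space of $Z$-ergodic components. By (F4), it is cohomologous to a homomorphism.

We do this for all $Q$. The group $S$ is simply-connected and $L$ has finite centre. So, over a finite extension, the $L$-component of the original cocycle is cohomologous to a homomorphism $\pi:S\to L$. By minimality, $\pi$ is onto. Suppose that $U\ne1$. Then $H$ has a quotient $L\ltimes V$, where $V$ is an irreducible $L$-module. This module is non-trivial because $H$ has no quotient $\RR$. The cocycle in $L\ltimes V$ defines a measurable, hence continuous, map $b$ as in Lemma~\ref{H1}. By that lemma, it is cohomologous to $\pi$, which contradicts minimality. Hence $H=L$. \qed

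\subsection{Finiteness of the centre}

\noindent{\sl Proof of Theorem~\ref{obstr}.}
Let $P$ be the ${\rm O}(p,q)$-bundle of orthonormal frames of $M$, and put $n_0=\dim P$. The solder form and the Levi-Civita connection combine to a parallelism $\omega:TP\to\RR^{n_0}$. The group $\Iso(M)$ preserves $\omega$ and acts freely and properly on $P$.

{\it Level sets.} Let $J_j$ be the map on $P$ formed by the structure functions of $\omega$ and their derivatives up to order $j$ along $\omega$-constant vector fields. It is invariant under isometries and ${\rm O}(p,q)$-equivariant, with values in a linear representation. Let $P'$ be the open dense invariant set on which $J_0,\dots,J_{n_0+1}$ have locally constant rank, and put $J=J_{n_0+1}$. Near a point of $P'$, two consecutive ranks agree, say those of $J_j$ and $J_{j+1}$. Then $J_{j+1}$ and, by differentiation, all higher $J_i$ are locally functions of $J_j$. So $\ker dJ=\ker dJ_{n_0}$ on $P'$, and the image of this kernel under $\omega$ depends only on the value of $J$. Consequently, each component $P_0$ of a level set of $J|_{P'}$ is a submanifold for which $\fk=\omega(TP_0)$ is a fixed subspace. The structure functions are constant on $P_0$. So $\fk$ is a Lie algebra, and $\omega|_{P_0}$ satisfies the Maurer--Cartan equation.

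{\it An invariant measure.} We apply Proposition~\ref{coc} to the derivative cocycle over an ergodic component of the volume on the image of $P'$ in $M$. We obtain a homomorphism $\pi:S\to{\rm O}(p,q)$, an $S$-space $X$ and a measurable map $\varphi:X\to P'$ with $s\varphi(x)=\varphi(sx)\pi(s)$. The image measure $\nu$ is invariant and ergodic for the action
$$s*y=s\,y\,\pi(s)^{-1},\qquad y\in P.$$
Since $J(s*y)=\pi(s)J(y)$, fact (F1) and ergodicity show that $J$ is almost everywhere equal to one $\pi(S)$-fixed vector. Each of the countably many components of its level set in $P'$ is invariant under $S$ and under $\pi(S)$. So $\nu$ is carried by one component $P_0$.

For $z\in Z$ we have $z*y=zy$. Thus $Z$ preserves $\nu$, and by properness its image in $\Iso(M)$ is relatively compact. Assume that this image is infinite. Then there is $z\in Z$ whose image generates a dense subgroup of a torus $T\ne1$. This torus commutes with $S$ and preserves $P_0$. Let $e_1,\dots,e_d$ be a basis of the kernel of $\exp:\ft\to T$. Choose $e_0=\sum_{i=1}^d\theta_ie_i$ such that $\exp e_0$ is the image of $z$. By density,
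\begin{equation}\label{indep}
1,\theta_1,\dots,\theta_d\quad\mbox{are linearly independent over }\QQ.
\end{equation}

{\it Holonomy.} Let $\tilde P_0$ be the universal cover of $P_0$ and $\Gamma$ its deck group. The actions of $\ft$, of $S$ from the left, and of $S$ from the right through $\pi$ lift to $\tilde P_0$. They commute with each other and with $\Gamma$. For $i\ge1$, the element $e_i$ acts as a deck transformation $\gamma_i$. The element $e_0$ acts as $y\mapsto\gamma_0(z*y)$ for a deck transformation $\gamma_0$. All of $\gamma_0,\dots,\gamma_d$ are central in $\Gamma$.

By Ado's theorem we may assume $\fk\subset\mathfrak{gl}_n(\RR)$. There is an immersion $\delta:\tilde P_0\to\GL_n(\RR)$ with $\delta^{-1}d\delta=\omega$. Each diffeomorphism $f$ of $\tilde P_0$ preserving $\omega$ satisfies $\delta\circ f=\rho(f)\delta$ for a matrix $\rho(f)$. The right action of $S$ is generated by $\omega$-constant fields, so it multiplies $\delta$ from the right by a representation of $S$. This representation and $\rho|_S$ are trivial on $Z$. Therefore $\delta(z*y)=\delta(y)$, and
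\begin{equation}\label{hol}
\rho(\gamma_i)=\rho(e_i),\qquad i=0,\dots,d.
\end{equation}
Moreover, $\rho|_\ft$ is non-trivial, since $T$ acts freely and $\delta$ is an immersion.

{\it A relation in every representation.} Let $\tau:\Gamma\to\GL_m(\CC)$ be any representation such that all eigenvalues of all $\tau(\gamma_i)$ are roots of unity. Let $N_i$ be the logarithm of the unipotent part of $\tau(\gamma_i)$. We claim that
\begin{equation}\label{rel}
N_0=\theta_1N_1+\dots+\theta_dN_d.
\end{equation}
The $N_i$ commute with $\tau(\Gamma)$ and with each other. Choose $k_0\ge1$ such that $\tau(\gamma_i)^{k_0}=e^{k_0N_i}$ for all $i$. On the flat bundle $E=(\tilde P_0\times\CC^m)/\Gamma$ over $P_0$ we let $S$ and $\ft$ act by
$$s[y,v]=[s*y,v],\qquad t\bullet[y,v]=[ty,e^{N(t)}v],\qquad\textstyle N\big(\sum_{i\ge1}t_ie_i\big)=\sum_{i\ge1}t_iN_i.$$
The elements $k_0e_1,\dots,k_0e_d$ act trivially. So $\ft$ acts through a torus, and it preserves a continuous Hermitian norm on $E$. For $k\in k_0\ZZ$ we have
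$$z^k[y,v]=[(ke_0)y,\,e^{kN_0}v]=(ke_0)\bullet\big[y,\,e^{k(N_0-N(e_0))}v\big].$$
If the nilpotent matrix $N_0-N(e_0)$ were non-zero, the norm of $z^k$ on every fibre would tend to infinity with $k$. On the other hand, by Proposition~\ref{coc}, the pull-back of $E$ to an extension of $(P_0,\nu)$ has a measurable $Z$-invariant frame. So these norms are bounded in measure. This proves (\ref{rel}).

{\it Conclusion.} We first apply (\ref{rel}) to a homomorphism $h:\Gamma\to\QQ$, viewed as a unipotent representation. This gives $h(\gamma_0)=\sum\theta_ih(\gamma_i)$, so $h(\gamma_i)=0$ for all $i$ by (\ref{indep}). Hence the $\gamma_i$ have finite order in $\Gamma/[\Gamma,\Gamma]$. In any representation $\tau$, a generalised eigenspace of $\tau(\gamma_i)$ is $\Gamma$-invariant, and the determinant on it is a character of $\Gamma$. So the eigenvalues of $\tau(\gamma_i)$ are always roots of unity, and (\ref{rel}) holds for every $\tau$.

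Now let $N_0,\dots,N_d$ belong to $\rho|_\Gamma$. We apply (\ref{rel}) to $\sigma^{-1}\circ\rho|_\Gamma$, where $\sigma$ is any field automorphism of $\CC$, and obtain
$$N_0=\sigma(\theta_1)N_1+\dots+\sigma(\theta_d)N_d.$$
The span of the vectors $(1,\sigma(\theta_1),\dots,\sigma(\theta_d))$ is stable under all automorphisms of $\CC$, so it is defined over $\QQ$. By (\ref{indep}), it is all of $\CC^{d+1}$. Thus $N_0=\dots=N_d=0$, and the $\rho(\gamma_i)$ have finite order. By (\ref{hol}), $\rho$ has finite image on the dense subgroup $\ZZ e_0+\dots+\ZZ e_d$ of $\ft$. So $\rho|_\ft$ is trivial, which is a contradiction. \qed

\begin{re}{\rm
Condition (iii) can fail only for simple factors of Hermitian type, since the other simple groups have finite fundamental group. For instance, the universal covers of ${\rm Sp}_{2n}(\RR)$ for $n\ge2$, of ${\rm SO}(2,n)^0$ for $n\ge3$ and of $\SU(p,q)$ for $p,q\ge2$ are not even subgroups of isometry groups of compact pseudo-Riemannian manifolds.

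Theorem~\ref{main} does not determine the smallest signature in which a given group occurs, and it says nothing about the group of components of $\Iso(M)$. We also do not decide when $\Phi$ can be taken trivial for groups that are neither linear nor solvable. In view of \cite{D}, we expect that this is not always possible.}
\end{re}

\begin{thebibliography}{BHV}
\small
\bibitem[AS]{AS} S. Adams, G. Stuck, The isometry group of a compact Lorentz manifold I, II. Invent. Math. 129 (1997), 239--261, 263--287.
\bibitem[BG]{BG} O. Baues, W. Globke, Rigidity of compact pseudo-Riemannian homogeneous spaces for solvable Lie groups. Int. Math. Res. Not. (2018), 3199--3223.
\bibitem[BGZ]{BGZ} O. Baues, W. Globke, A. Zeghib, Isometry Lie algebras of indefinite homogeneous spaces of finite volume. Proc. London Math. Soc. 119 (2019), 1115--1148.
\bibitem[BD]{BD} E. Bedford, J. Dadok, Bounded domains with prescribed group of automorphisms. Comment. Math. Helv. 62 (1987), 561--572.
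\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette, Kazhdan's property (T). Cambridge University Press, 2008.
\bibitem[B1]{B1} A. Borel, Compact Clifford--Klein forms of symmetric spaces. Topology 2 (1963), 111--122.
\bibitem[B2]{B2} A. Borel, Linear algebraic groups. Second edition, Springer, 1991.
\bibitem[BHC]{BHC} A. Borel, Harish-Chandra, Arithmetic subgroups of algebraic groups. Ann. of Math. 75 (1962), 485--535.
\bibitem[D]{D} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. C. R. Acad. Sci. Paris 287 (1978), 203--208.
\bibitem[FM]{FM} D. Fisher, G. A. Margulis, Local rigidity for cocycles. Surveys in Differential Geometry VIII (2003), 191--234.
\bibitem[F]{F} H. Furstenberg, A note on Borel's density theorem. Proc. Amer. Math. Soc. 55 (1976), 209--212.
\bibitem[GP]{GP} N. L. Gordeev, V. L. Popov, Automorphism groups of finite dimensional simple algebras. Ann. of Math. 158 (2003), 1041--1065.
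\bibitem[G]{G} M. Gromov, Rigid transformations groups. In: G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988, 65--139.
\bibitem[Ho]{Ho} G. Hochschild, The structure of Lie groups. Holden-Day, 1965.
\bibitem[K]{K} I. Kath, Existence of cocompact lattices in Lie groups with a bi-invariant metric of index 2. arXiv:1802.06539.
\bibitem[M]{M} K. Melnick, Rigidity of transformation groups in differential geometry. arXiv:2009.13937.
\bibitem[Q]{Q} R. Quiroga-Barranco, Isometric actions of simple Lie groups on pseudoRiemannian manifolds. Ann. of Math. 164 (2006), 941--969.
\bibitem[SZ]{SZ} R. Saerens, W. R. Zame, The isometry groups of manifolds and the automorphism groups of domains. Trans. Amer. Math. Soc. 301 (1987), 413--429.
\bibitem[Sch]{Sch} K. Schmidt, Cocycles on ergodic transformation groups. Macmillan, Delhi, 1977.
\bibitem[ST]{ST} M. Stover, D. Toledo, Residual finiteness for central extensions of lattices in ${\rm PU}(n,1)$ and negatively curved projective varieties. arXiv:2108.12404.
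\bibitem[Ze]{Ze} A. Zeghib, The identity component of the isometry group of a compact Lorentz manifold. Duke Math. J. 92 (1998), 321--333.
\bibitem[Z1]{Z1} R. J. Zimmer, Ergodic theory and semisimple groups. Birkh\"auser, 1984.
\bibitem[Z2]{Z2} R. J. Zimmer, On the automorphism group of a compact Lorentz manifold and other geometric manifolds. Invent. Math. 83 (1986), 411--424.
\bibitem[Z3]{Z3} R. J. Zimmer, On the algebraic hull of an automorphism group of a principal bundle. Comment. Math. Helv. 65 (1990), 375--387.
\end{thebibliography}
\end{document}
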